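\documentclass[10pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\inp}[2]{\left\langle #1,#2 \right\rangle}
\newcommand{\norm}[1]{\left\| #1 \right\|}

\begin{document}

\title{Contractive Representations of Logmodular Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that every contractive representation of a logmodular
  algebra has exactly one positive extension to the containing
  C*-algebra. This removes the 2-contractivity hypothesis from an
  extension theorem of Paulsen and Raghupathi and from the dilation
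  theorem of Foias and Suciu. In particular, every contractive
  representation of $H^\infty(\bb D)$, or of any other uniform
  logmodular algebra, is completely contractive. The proof linearizes
  an order preserving map by means of an invariant mean. As an
  application we obtain a matrix factorization whose scalar factors
  are the same for all uniform logmodular algebras.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\A$ is a norm closed subalgebra of a unital
$C^*$-algebra $\B$, containing the unit, and a \emph{representation}
of $\A$ is a unital contractive homomorphism $\rho:\A\to B(\cH)$.
Arveson~\cite{Ar2} showed that $\rho$ is a compression of a
$*$-representation of $\B$ exactly when it is completely contractive,
or equivalently, when it extends to a completely positive map on $\B$.
One would therefore like to know for which algebras contractivity
alone is enough.

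It is enough for the disk algebra, by Sz.-Nagy's dilation theorem.
More generally, it is enough for a Dirichlet algebra
$\A\subseteq C(X)$, because the positive map
$a+\bar c\mapsto\rho(a)+\rho(c)^*$ is then densely defined. This
argument fails for $H^\infty(\bb D)$, which is not Dirichlet but only
\emph{logmodular}. Paulsen and Raghupathi~\cite{PR} record as open the
question whether all representations of a logmodular algebra are
completely contractive. They single out two cases: $H^\infty(\bb D)$
and the upper triangular operators on $\ell^2(\bb N)$. In both, the
difficulty lies with representations that are not weak*-continuous.

The known general results assume some matrix contractivity. Call
$\rho$ \emph{$C_n$-contractive} if, applied entrywise, it is
contractive on columns of length $n$, and \emph{$R_n$-contractive} if
the same holds for rows. Foias and Suciu~\cite{FS} obtained a dilation
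for representations of uniform logmodular algebras that are $R_2$- and
$C_2$-contractive. Under the same two hypotheses, Paulsen and
Raghupathi proved that a representation of an arbitrary logmodular
algebra has a positive extension $\Phi$ to $\B$ satisfying
\begin{equation}\label{schwarz}
  \Phi(a^*a)\ge\rho(a)^*\rho(a),\qquad
  \Phi(aa^*)\ge\rho(a)\rho(a)^*\qquad(a\in\A),
\end{equation}
and that only one positive extension satisfies~\eqref{schwarz}.
Juschenko~\cite{Ju} later settled the question for logmodular
subalgebras of $M_n$ by showing that they are block upper triangular,
and Bhat and Kumar~\cite{BK} proved that reflexive logmodular algebras
on a separable Hilbert space are nest algebras.

In this paper we dispense with both hypotheses. We prove that
\emph{every} representation of a logmodular algebra extends to a
positive map on $\B$, and that this extension is unique among
\emph{all} positive maps (Theorem~\ref{main}). The two inequalities
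in~\eqref{schwarz} turn out to be separately equivalent to $C_2$- and
$R_2$-contractivity, so the theorem of~\cite{PR} is a special case.
Since positive maps on $C(X)$ are completely positive, every
representation of a uniform logmodular algebra is completely
contractive. This answers the question for $H^\infty(\bb D)$, and
indeed whenever $\B$ is commutative.

The proofs in~\cite{FS} and~\cite{PR} assemble $\Phi$ from dominating
functionals, one for each vector, and the matrix hypotheses are needed
to produce these functionals. We work instead with the nonlinear map
$a^*a\mapsto\rho(a)^*\rho(a)$, which contractivity alone makes order
preserving. We rescale it at the identity and average its increments.
The averaging is borrowed from the linearization of Lipschitz maps
between Banach spaces, due to Lindenstrauss~\cite{Li} and, in terms of
invariant means, to Pe{\l}czy\'nski~\cite{Pe}; see
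also~\cite[Chapter~7]{BeL}.

For uniqueness we play an invertible element against its inverse, as
in Hoffman's theorem on representing measures~\cite{Ho} and its
non-commutative versions in Blecher and Labuschagne~\cite{BL} and
in~\cite{PR}. Those versions rely on~\eqref{schwarz}. We show that
Kadison's inequality, which holds for all unital positive maps,
suffices if it is applied to three related elements.

For non-commutative $\B$ we do not settle the question in general. We
prove that $\Phi$ is completely positive for a class of algebras of
matrix-valued functions, and for any logmodular algebra when one of
the inequalities in~\eqref{schwarz} is an identity. For the upper
triangular operators on $\ell^2(\bb N)$ we obtain the unique positive
extension, but its complete positivity remains open.

\section{Definitions and Examples}

We write $\B_{sa}$ for the selfadjoint elements of $\B$ and
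$\B_+^{-1}$ for the positive invertible ones. The group of invertible
elements of $\A$ is denoted $\A^{-1}$. As in~\cite{BL}, $\A$ is
\emph{logmodular} in $\B$ when
\[\cP=\{a^*a : a\in\A^{-1}\}\]
is dense in $\B_+^{-1}$. Taking inverses shows that $\A^*$ is then
logmodular too. When $\B=C(X)$ we speak of a \emph{uniform} logmodular
algebra. Nothing is lost by assuming $\A$ closed, since logmodularity
and representations both pass to the closure.

The basic uniform examples are the Dirichlet algebras and
$H^\infty(\bb D)\subseteq L^\infty(\bb T)$; see~\cite{Ho}.
Non-commutative examples include the upper triangular operators on
$\ell^2(\bb N)$ \cite{Ar3} and the finite maximal subdiagonal
algebras~\cite{Ar1}. One of the latter is
\begin{equation}\label{example}
  \{f\in M_k(H^\infty(\bb D)) : f(0)\text{ is upper triangular}\}
  \subseteq M_k(L^\infty(\bb T)).
\end{equation}
Further examples come from bounded direct products.

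\begin{lemma}\label{product}
  If $\A_i$ is logmodular in $\B_i$ for each $i\in I$, then
  $\prod_i\A_i$ is logmodular in $\prod_i\B_i$.
\end{lemma}

\begin{proof}
  Let $b=(b_i)\ge\delta>0$ and $0<\epsilon<\delta/2$. Choose
  $a_i\in\A_i^{-1}$ with $\norm{a_i^*a_i-b_i}\le\epsilon$. Then
  $\norm{a_i}^2\le\norm b+\epsilon$ and
  $\norm{a_i^{-1}}^2\le2/\delta$. Hence $a=(a_i)$ is invertible in
  $\prod_i\A_i$, and $\norm{a^*a-b}\le\epsilon$.
\end{proof}

We use the following facts about a unital positive map
$\Psi:\B\to B(\cH)$; see~\cite{Pa}. It is contractive and preserves
adjoints. It satisfies Kadison's inequality~\cite{Ka},
$\Psi(x^2)\ge\Psi(x)^2$ for $x\in\B_{sa}$. We also use Stinespring's
theorem~\cite{St} that every positive map on $C(X)$ is completely
positive.

\section{Two Results on Positive Maps}

Neither result of this section involves logmodularity. The first is an
ordered analogue of the Lindenstrauss--Pe{\l}czy\'nski linearization,
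and it will produce our extension.

\begin{thm}\label{linearize}
  Let $D:\B_{sa}\to B(\cH)_{sa}$ be an order preserving map, not
  necessarily linear, such that $D(x+\lambda1)=D(x)+\lambda I$ for all
  $x\in\B_{sa}$ and $\lambda\in\bb R$. Then there is a unital positive
  linear map $\Phi:\B\to B(\cH)$ with the following property. If
  $y\in\B_{sa}$, $T\in B(\cH)_{sa}$ and
  \[D(x+y)-D(x)\ge T\quad\text{for every }x\in\B_{sa},\]
  then $\Phi(y)\ge T$. The same holds with both inequalities replaced
  by equalities.
\end{thm}

\begin{proof}
  From $x-\norm y1\le x+y\le x+\norm y1$ we get
  $\norm{D(x+y)-D(x)}\le\norm y$. The additive group $\B_{sa}$ is
  abelian, so there is a translation invariant state $m$ on
  $\ell^\infty(\B_{sa})$. For $y\in\B_{sa}$ define $\Phi(y)$ by
  \[\inp{\Phi(y)h}{k}
    =m\bigl(x\mapsto\inp{(D(x+y)-D(x))h}{k}\bigr),\qquad h,k\in\cH.\]
  Then $\Phi(y)$ is selfadjoint and $\norm{\Phi(y)}\le\norm y$. Since
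  $m$ is a state, $\Phi$ has the property in the statement. In
  particular $\Phi(1)=I$, and $\Phi(y)\ge0$ when $y\ge0$.

  For $y,z\in\B_{sa}$ we have
  \[D(x+y+z)-D(x)=\bigl(D(x+y+z)-D(x+y)\bigr)+\bigl(D(x+y)-D(x)\bigr).\]
  Invariance of $m$ under $x\mapsto x+y$ gives
  $\Phi(y+z)=\Phi(z)+\Phi(y)$. Thus $\Phi$ is additive and continuous,
  hence real linear. Its complex linear extension to $\B$ is the
  required map.
\end{proof}

The second result will give uniqueness. For an element $a$ of any
$C^*$-algebra, put
\[S(a)=a^*a+aa^*.\]

\begin{prop}\label{kadison}
  Let $\Psi:\B\to B(\cH)$ be unital and positive. Suppose that
  $a\in\B$ and $\Psi(a)$ are invertible, that
  $\Psi(a^{-1})=\Psi(a)^{-1}$, and that
  $\norm{a^*a-1}\le\delta\le1/2$. Then
  \[0\le\Psi(S(a))-S(\Psi(a))\le4\delta^2I.\]
\end{prop}

\begin{proof}
  If $b=x+iy$ with $x,y\in\B_{sa}$, then $S(b)=2(x^2+y^2)$. So
  Kadison's inequality gives $\Psi(S(b))\ge S(\Psi(b))$ for all
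  $b\in\B$.

  For an invertible element $b$ of a $C^*$-algebra,
  \[S(b)+S(b^{-1})=4+g(b^*b)+g(bb^*),\qquad g(s)=(s-1)^2/s\ge0.\]
  The elements $a^*a$ and $aa^*$ have the same spectrum, and
  $g\le2\delta^2$ there. Hence $S(a)+S(a^{-1})\le4+4\delta^2$. On the
  other hand, $T=\Psi(a)$ satisfies $S(T)+S(T^{-1})\ge4I$. Therefore
  \[\bigl(\Psi(S(a))-S(T)\bigr)+\bigl(\Psi(S(a^{-1}))-S(T^{-1})\bigr)
    \le4\delta^2I.\]
  Both summands are positive, and the result follows.
\end{proof}

\section{Positive Extensions of Representations}

In this section $\A$ is logmodular in $\B$ and $\rho:\A\to B(\cH)$ is
a representation. All $O$-estimates are in norm.

\begin{lemma}\label{F}
  There is a norm continuous map $F:\B_+^{-1}\to B(\cH)_+$ such that
  \begin{enumerate}
  \item $F(1)=I$, and $F(\lambda b)=\lambda F(b)$ for $\lambda>0$,
  \item $F(b)\le F(b')$ whenever $b\le b'$,
  \item $F(a^*ba)=\rho(a)^*F(b)\rho(a)$ for $a\in\A^{-1}$,
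  \item $\norm{F(b)-F(b')}\le(\beta/\alpha)\norm{b-b'}$ whenever $b$
    and $b'$ lie between the scalars $\alpha>0$ and $\beta$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $a,c\in\A^{-1}$ with $a^*a\le c^*c$. Then $\norm{ac^{-1}}\le1$,
  so
  \[\rho(a)^*\rho(a)=\rho(c)^*\rho(ac^{-1})^*\rho(ac^{-1})\rho(c)
    \le\rho(c)^*\rho(c).\]
  Consequently $F(a^*a)=\rho(a)^*\rho(a)$ is well defined on $\cP$ and
  satisfies (1), (2) and (3) there. Property (4) follows from (1) and
  (2). Indeed $b\le(1+\alpha^{-1}\norm{b-b'})b'$, whence
  \[F(b)-F(b')\le\alpha^{-1}\norm{b-b'}F(b')
    \le(\beta/\alpha)\norm{b-b'}I,\]
  and we may interchange $b$ and $b'$.

  By (4) and the density of $\cP$, the map $F$ extends continuously to
  $\B_+^{-1}$, and (1) and (3) persist. Suppose that $b\le b'$, and
  take $b_n\to b$ and $b_n'\to b'$ with $b_n,b_n'\in\cP$. For each
  $\epsilon>0$ we eventually have $b_n\le(1+\epsilon)b_n'$. So
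  $F(b)\le(1+\epsilon)F(b')$, which proves (2). Now (4) follows as
  before.
\end{proof}

\begin{prop}\label{exists}
  There is a positive linear map $\Phi:\B\to B(\cH)$ that extends
  $\rho$.
\end{prop}

\begin{proof}
  Let $x\in\B_{sa}$ and $n>\norm x$. By parts (1) and (2) of
  Lemma~\ref{F},
  \begin{equation}\label{bound}
    \norm{F(1+x/n)-I}\le\norm x/n.
  \end{equation}
  Fix a free ultrafilter $\mathcal U$ on $\bb N$. By~\eqref{bound} we
  may define
  \begin{equation}\label{D}
    D(x)=\lim_{n\to\mathcal U}n\bigl(F(1+x/n)-I\bigr)
  \end{equation}
  in the weak operator topology. The map $D$ is order preserving
  because $F$ is.

  Now fix $a\in\A$ and $x\in\B_{sa}$. For large $n$, the element
  $c_n=1+a/n$ lies in $\A^{-1}$, and
  \[c_n^*(1+x/n)c_n=1+(x+a+a^*)/n+O(n^{-2}).\]
  Using parts (4) and (3) of Lemma~\ref{F}, and then~\eqref{bound}, we
  obtain
  \begin{align*}
    F\bigl(1+(x+a+a^*)/n\bigr)
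    &=\rho(c_n)^*F(1+x/n)\rho(c_n)+O(n^{-2})\\
    &=F(1+x/n)+\bigl(\rho(a)+\rho(a)^*\bigr)/n+O(n^{-2}).
  \end{align*}
  Hence
  \begin{equation}\label{translate}
    D(x+a+a^*)-D(x)=\rho(a)+\rho(a)^*\qquad(x\in\B_{sa},\ a\in\A).
  \end{equation}
  Taking $a$ to be a real scalar shows that Theorem~\ref{linearize}
  applies to $D$. By~\eqref{translate}, the resulting positive map
  satisfies $\Phi(a+a^*)=\rho(a)+\rho(a)^*$. Replacing $a$ by $ia$
  gives $\Phi(a-a^*)=\rho(a)-\rho(a)^*$. So $\Phi(a)=\rho(a)$.
\end{proof}

This construction involves the choice of an ultrafilter and of a mean.
The next result shows that the outcome depends on neither.

\begin{prop}\label{unique}
  The representation $\rho$ has at most one positive extension to
  $\B$, and such an extension takes its values in $C^*(\rho(\A))$.
\end{prop}

\begin{proof}
  Fix $x\in\B_{sa}$. For small $t>0$ choose $a=a_t$ and then $c=c_t$
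  in $\A^{-1}$ with
  \[\norm{a^*a-(1+tx)}\le t^2,\qquad\norm{c^*c-aa^*}\le t^2.\]
  Put $p=a^*a$, $q=aa^*$ and $r=cc^*$. For invertible $b$, the elements
  $b^*b$ and $bb^*$ have the same spectrum, so each of $p,q,r$ is
  $1+O(t)$. It follows that
  \begin{align*}
    (ca)^*(ca)&=a^*(c^*c)a=p^2+O(t^2)=2p-1+O(t^2),\\
    (ca)(ca)^*&=c(aa^*)c^*=r^2+O(t^2)=2r-1+O(t^2).
  \end{align*}
  Also $S(a)=p+q$ and $S(c)=q+r+O(t^2)$. We can therefore eliminate
  $q$ and $r$:
  \begin{equation}\label{three}
    2S(a)-2S(c)+S(ca)=4p-2+O(t^2)=2+4tx+O(t^2).
  \end{equation}

  Let $\Psi$ be any positive extension of $\rho$.
  Proposition~\ref{kadison} applies to each of $a$, $c$ and $ca$, with
  $\delta=O(t)$. Applying $\Psi$ to~\eqref{three}, we find that
  \[\Psi(x)=\lim_{t\to0^+}\frac1{4t}
    \Bigl(2S(\rho(a_t))-2S(\rho(c_t))+S(\rho(c_ta_t))-2I\Bigr)\]
  in norm. The right hand side does not involve $\Psi$ and lies in
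  $C^*(\rho(\A))$.
\end{proof}

We arrive at the main theorem. Its second half identifies exactly what
the hypotheses of~\cite{PR} contribute. The equivalence of (1) and (3)
is proved in~\cite{PR}.

\begin{thm}\label{main}
  Let $\A\subseteq\B$ be logmodular and let $\rho:\A\to B(\cH)$ be a
  unital contractive homomorphism. Then there is exactly one positive
  linear map $\Phi:\B\to B(\cH)$ extending $\rho$, and its range lies
  in $C^*(\rho(\A))$. Moreover, the following are equivalent:
  \begin{enumerate}
  \item $\rho$ is $C_2$-contractive,
  \item $\Phi(a^*a)\ge\rho(a)^*\rho(a)$ for every $a\in\A$,
  \item $\rho$ is $C_n$-contractive for every $n$.
  \end{enumerate}
  The same holds for rows, with $\Phi(aa^*)\ge\rho(a)\rho(a)^*$ in
  place of the inequality in~(2).
\end{thm}

\begin{proof}
  The first assertion combines Propositions~\ref{exists}
  and~\ref{unique}.

  Assume (1). Let $a\in\A$, and let $b=e^*e$ with $e\in\A^{-1}$. Given
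  $\epsilon>0$, choose $c\in\A^{-1}$ with
  $b+a^*a\le c^*c\le b+a^*a+\epsilon$. The column with entries
  $ec^{-1}$ and $ac^{-1}$ is a contraction, so
  $F(b)+\rho(a)^*\rho(a)\le F(c^*c)$. Letting $\epsilon\to0$ gives
  \[F(b+a^*a)\ge F(b)+\rho(a)^*\rho(a).\]
  By continuity this holds for all $b\in\B_+^{-1}$. Replace $b$ by
  $1+x/n$ and $a$ by $a/\sqrt n$. Then~\eqref{D} yields
  $D(x+a^*a)-D(x)\ge\rho(a)^*\rho(a)$ for all $x\in\B_{sa}$, and (2)
  follows from Theorem~\ref{linearize}.

  If (2) holds and $\sum_ja_j^*a_j\le1$, then
  $\sum_j\rho(a_j)^*\rho(a_j)\le\Phi(\sum_ja_j^*a_j)\le I$. So (2)
  implies (3), which contains (1). For rows, apply what we have proved
  to the representation $a^*\mapsto\rho(a)^*$ of $\A^*$, whose unique
  positive extension is again $\Phi$.
\end{proof}

For commutative $\B$ this settles the dilation problem.

\begin{cor}\label{uniform}
  Every representation $\rho:\A\to B(\cH)$ of a uniform logmodular
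  algebra $\A\subseteq C(X)$ is completely contractive. There are a
  unital $*$-homomorphism $\pi:C(X)\to B(\mathcal K)$ and an isometry
  $V:\cH\to\mathcal K$ with
  \[\rho(a)=V^*\pi(a)V\qquad(a\in\A),\]
  and a minimal such pair is unique up to unitary equivalence. In
  particular, every representation of $H^\infty(\bb D)$ is completely
  contractive.
\end{cor}

\begin{proof}
  The positive extension $\Phi$ has a commutative domain, so it is
  completely positive. Let $(\pi,V)$ be its minimal Stinespring
  representation~\cite{St}. If $(\pi',V')$ is another minimal dilation
  of $\rho$, then $V'^*\pi'(\cdot)V'=\Phi$ by Theorem~\ref{main}.
  Minimal Stinespring representations of the same map are unitarily
  equivalent.
\end{proof}

We next give two non-commutative situations in which $\Phi$ is
completely positive. The first rests on the following consequence of
uniqueness.

\begin{lemma}\label{bimodule}
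  For $d\in\A\cap\A^*$ and $b\in\B$, we have
  $\Phi(db)=\rho(d)\Phi(b)$ and $\Phi(bd)=\Phi(b)\rho(d)$.
\end{lemma}

\begin{proof}
  Let $c$ be invertible in the $C^*$-algebra $\A\cap\A^*$. Then
  $\rho(c^*)=\rho(c)^*$, and
  \[b\mapsto\rho(c^*)^{-1}\Phi(c^*bc)\rho(c)^{-1}\]
  is a positive extension of $\rho$. It must equal $\Phi$, so
  $\Phi(c^*bc)=\rho(c)^*\Phi(b)\rho(c)$. Take $c=1+\lambda d$ for small
  $\lambda\in\bb C$. Comparing the coefficients of $\lambda$ gives the
  second identity, and taking adjoints gives the first.
\end{proof}

\begin{cor}\label{matrix}
  Let $\A$ be logmodular in $\B=M_k(C(X))$. Then every representation
  of $\A$ is completely bounded, with a bound depending only on $k$.
  Suppose in addition that for each $x\in X$ the algebra
  $\{d(x):d\in\A\cap\A^*\}$ has a cyclic vector in $\bb C^k$. Then
  every representation of $\A$ is completely contractive.
\end{cor}

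\begin{proof}
  Fix a basis $\{P_l\}$ of $M_k$ consisting of positive matrices, and
  write $b=\sum_l\theta_l(b)P_l$ for $b\in\B$. Each
  $\theta_l:\B\to C(X)$ is a fixed linear combination of matrix
  entries, so it is completely bounded. Each map $f\mapsto\Phi(fP_l)$
  is positive on $C(X)$, hence completely positive, with norm at most
  $\norm{P_l}$. This proves the first assertion.

  For the second, let $P\in M_n(\B)$ be positive, let $x\in X$, and let
  $\xi$ be a cyclic vector at $x$. The matrix $P(x)$ is a finite sum
  of block matrices $(w_iw_j^*)_{i,j}$ with $w_i\in\bb C^k$, and we can
  write $w_i=d_i(x)\xi$ with $d_i\in\A\cap\A^*$. Thus $P$ agrees at
  $x$ with a finite sum of matrices $(d_i\xi\xi^*d_j^*)$. A partition
  of unity now approximates $P$ in norm by finite sums of matrices
  $(d_ibd_j^*)$, where $b=f\xi\xi^*$ with $f\in C(X)_+$. By
  Lemma~\ref{bimodule},
  \[\bigl(\Phi(d_ibd_j^*)\bigr)
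    =\bigl(\rho(d_i)\Phi(b)\rho(d_j)^*\bigr)\ge0.\]
  Hence $\Phi$ is completely positive.
\end{proof}

The cyclicity condition holds whenever $\A$ contains the constant
diagonal matrices, as the algebra in~\eqref{example} does. Our second
result places no restriction on $\B$.

\begin{thm}\label{equality}
  If $\Phi(a^*a)=\rho(a)^*\rho(a)$ for all $a\in\A$, or if
  $\Phi(aa^*)=\rho(a)\rho(a)^*$ for all $a\in\A$, then $\Phi$ is
  completely positive.
\end{thm}

\begin{proof}
  Passing to $\A^*$ if necessary, we assume the first identity. It
  gives $\Phi(a^*ba)=\rho(a)^*\Phi(b)\rho(a)$ for $a\in\A$ and
  $b\in\cP$. By density, linearity and polarization,
  \begin{equation}\label{module}
    \Phi(a^*bc)=\rho(a)^*\Phi(b)\rho(c)\qquad(a,c\in\A,\ b\in\B).
  \end{equation}
  Let $n\ge2$ and suppose inductively that $\Phi$ is $(n-1)$-positive.
  It suffices to prove that $(\Phi(x_i^*x_j))\ge0$ for all
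  $x_1,\ldots,x_n\in\B$.

  First let the $x_j$ be unitary, put $u=x_nx_1^*$, and let
  $\epsilon>0$. Choose finitely many continuous functions $g_l\ge0$ on
  $\bb T$ with $\sum_lg_l^2=1$, each supported within distance
  $\epsilon$ of a point $\lambda_l$. The rectangular matrix
  $Z=(g_l(u)x_j)_{l,j}$ satisfies $Z^*Z=(x_i^*x_j)$. Form $Y$ by
  replacing the last column of $Z$ with $(\lambda_lg_l(u)x_1)_l$. The
  only nonzero column of $Z-Y$ is $(g_l(u)(u-\lambda_l)x_1)_l$, so
  $\norm{Z-Y}\le\epsilon$. In each row of $Y$, the last entry is a
  scalar multiple of the first. Hence $Y^*Y=\sum_lC_l^*Q_lC_l$, with
  $Q_l\in M_{n-1}(\B)$ positive and $C_l\in M_{n-1,n}$ scalar. So
  $\Phi$, applied entrywise, maps $Y^*Y$ to a positive operator.
  Letting $\epsilon\to0$ proves the claim for unitaries.
  By~\eqref{module}, the claim then holds for $x_j=u_ja_j$ with $u_j$
  unitary and $a_j\in\A$.

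  For general $x_j$, choose $a_j\in\A^{-1}$ with
  $x_j^*x_j\le a_j^*a_j\le x_j^*x_j+\epsilon$. Then $x_ja_j^{-1}$ is a
  contraction. By the Russo--Dye theorem~\cite{RD} it is a limit of
  convex combinations of unitaries. Average the matrices
  $(a_i^*u_i^*u_ja_j)$ over these combinations, independently in
  $u_1,\ldots,u_n$, and pass to the limit. The resulting matrix has
  off-diagonal entries $x_i^*x_j$ and diagonal entries $a_j^*a_j$, and
  its image under $\Phi$ is positive. Letting $\epsilon\to0$ completes
  the induction.
\end{proof}

\section{Uniform Matrix Factorization}

The Blecher--Paulsen factorization theorem (\cite{BP},
\cite[Corollary~18.11]{Pa}) states that all representations of a
unital operator algebra $\A$ are completely contractive if and only
if, for every $n$, each $f\in M_n(\A)$ with $\norm f<1$ is a product
\begin{equation}\label{factor}
  f=C_0D_1C_1\cdots D_mC_m.
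\end{equation}
Here the $C_i$ are rectangular scalar matrices, the $D_i$ are diagonal
matrices over $\A$, and every factor has norm less than one.

For uniform logmodular algebras, Paulsen and Raghupathi~\cite{PR}
obtained a factorization in which the $D_i$ have $2\times1$ and
$1\times2$ diagonal blocks. Corollary~\ref{uniform} shows that
$1\times1$ blocks suffice. Because it applies to direct products, it
also lets us fix the length, the sizes and the scalar factors in
advance. For instance, over the disk algebra they do not depend on the
degree of a matrix polynomial. Factorizations of bounded length were
studied, in connection with similarity problems, by Pisier~\cite{Pi}.

\begin{thm}\label{universal}
  Let $n\ge1$ and $0<r<1$. There are an integer $m$ and scalar matrices
  $C_0,\ldots,C_m$ of norm less than one, depending only on $n$ and
  $r$, with the following property. For every uniform logmodular
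  algebra $\A$ and every $f\in M_n(\A)$ with $\norm f\le r$, there are
  diagonal matrices $D_1,\ldots,D_m$ over $\A$, of norm less than one,
  such that~\eqref{factor} holds.
\end{thm}

\begin{proof}
  Let $J$ be the set of all finite tuples $C=(C_0,\ldots,C_m)$ of
  scalar matrices of norm less than one whose product is defined and
  is $n\times n$. Suppose the theorem is false. Then for each $C\in J$
  there are a uniform logmodular algebra $\A_C$ and a matrix
  $f_C\in M_n(\A_C)$, with $\norm{f_C}\le r$, that has no such
  factorization with scalar factors $C$.

  By Lemma~\ref{product}, $\A=\prod_{C\in J}\A_C$ is logmodular in a
  commutative $C^*$-algebra. The matrix $f=(f_C)\in M_n(\A)$ has norm
  at most $r$. By Corollary~\ref{uniform} and the Blecher--Paulsen
  theorem, $f$ has a factorization~\eqref{factor}, with scalar factors
  $C'\in J$, say. Reading off the coordinate $C'$ contradicts the
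  choice of $f_{C'}$.
\end{proof}

It follows that Corollary~\ref{uniform} is stable at each matrix
level.

\begin{cor}
  For every $n\ge1$ and $\epsilon>0$ there is a $\delta>0$ with the
  following property. If $\rho$ is a unital homomorphism of a uniform
  logmodular algebra into $B(\cH)$ and $\norm\rho\le1+\delta$, then
  $\norm{\mathrm{id}_{M_n}\otimes\rho}\le1+\epsilon$.
\end{cor}

\begin{proof}
  Choose $r<1$ with $r^{-1}<1+\epsilon$, and let $m$ be as in
  Theorem~\ref{universal}. Applying $\rho$ to~\eqref{factor} gives
  $\norm{\mathrm{id}_{M_n}\otimes\rho}\le r^{-1}(1+\delta)^m$. This is
  at most $1+\epsilon$ for small $\delta$.
\end{proof}

The proof of Theorem~\ref{universal} uses commutativity only through
Corollary~\ref{uniform}. So if representations of all logmodular
algebras are completely contractive, then there are scalar factors
that work simultaneously for the upper triangular matrices of every
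size. By Theorem~\ref{main}, what remains of the general problem
concerns a single, canonically defined map.

\begin{ques}
  Let $\rho$ be a representation of a logmodular subalgebra of a
  non-commutative $C^*$-algebra. Must its positive extension be
  completely positive? Must it at least satisfy~\eqref{schwarz}?
\end{ques}

\end{document}
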